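\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\mC}{\mathbb C}
\newcommand{\mP}{\mathbb P}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mO}{\mathbb O}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
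\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Res}{Res}

\title{Non-Trivial Bundles and Hecke Curves.\\
Stability of the Tangent Sheaf of the Moduli Space of $G$-Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the moduli space of stable vector bundles of rank $r$ with a fixed
determinant of degree prime to $r$ has a stable tangent bundle. This holds for every
$r\geq2$ and every complex curve of genus $g\geq2$. For $g\geq3$ we prove the same for
the tangent sheaf of the moduli space of $G$-bundles, where $G$ is any simple complex
group and the characteristic class is arbitrary. The degree of a quotient sheaf on a
Hecke curve is estimated by means of the minimal nilpotent orbit. Its rank is estimated
by means of a flat bundle of the given characteristic class whose adjoint bundle is a sum
of line bundles.
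\end{abstract}

\section{Introduction}

Let $\Sigma$ be a smooth projective complex curve of genus $g\geq2$, and let $\xi$ be a
line bundle on $\Sigma$ of degree prime to $r\geq2$. The moduli space
${\rm SU}_\Sigma(r,\xi)$ of stable bundles of rank $r$ with determinant $\xi$ is a Fano
manifold of Picard number one \cite{Ra}. A long-standing conjecture says that its tangent
bundle is stable. Stability is necessary for the existence of a K\"ahler--Einstein metric
on this manifold. It is not a general property of Fano manifolds of Picard number one, as
the examples of Kanemitsu show \cite{Ka}.

The question makes sense for any simple complex Lie algebra $\fg$. Let $\bar G$ be the
simply connected group with this Lie algebra, $\cZ$ its center, and
$G^{\rm ad}=\bar G/\cZ$. The topological type of a $G^{\rm ad}$-bundle is its
\emph{characteristic class} $\zeta\in H^2(\Sigma,\cZ)\cong\cZ$. By a \emph{moduli space of
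type $\fg$} we mean one of the following coarse moduli spaces:
\begin{itemize}\itemsep=0pt
\item[(a)] the space of semistable $G$-bundles of a fixed topological type, where $G$ is
any connected group with Lie algebra $\fg$;
\item[(b)] the space of semistable $\hat G$-bundles with a fixed determinant. Here
$\hat G$ is a connected reductive group with commutator subgroup $\bar G$, and the
determinant is the induced $\hat G/\bar G$-bundle.
\end{itemize}
For $\hat G={\rm GL}_r$ case (b) gives ${\rm SU}_\Sigma(r,\xi)$, with $\xi$ of any degree.
Each such space $M$ is a normal projective variety \cite{Rn} of dimension
\[
N=(g-1)n,\qquad n=\dim\fg .
\]
Let $\Theta$ be an ample class on $M$. The tangent sheaf $T_M$ is \emph{stable} if
\[
\frac{c_1(\cF)\cdot\Theta^{N-1}}{\rk\cF}<\frac{c_1(T_M)\cdot\Theta^{N-1}}{N}
\]
for every subsheaf $\cF\subset T_M$ with $0<\rk\cF<N$.

The conjecture was proved for $r=2$ by Hwang \cite{Hw2}. He restricted subsheaves to the
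Hecke curves of Narasimhan and Ramanan \cite{NR2}, following his general method for Fano
manifolds \cite{Hw1}. Hecke curves in higher rank were studied in \cite{HR}. Stability in
higher rank was announced in the preprint \cite{Iy}, but to our knowledge that argument
has not been completed. For symplectic and orthogonal bundles, Choe, Hitching and Hong
\cite{CHH} proved under some restrictions that the tangent bundle is simple, which is
weaker than stability. We know of no earlier result for the exceptional groups.

\emph{Our purpose} is to prove the conjecture in every rank and to extend it to all simple
groups and all characteristic classes.

\begin{theorem}
{\rm 1.} If $g\geq3$, then the tangent sheaf of every moduli space of type $\fg$ is stable.

{\rm 2.} If $\deg\xi$ is prime to $r$, then the tangent bundle of
${\rm SU}_\Sigma(r,\xi)$ is stable for every $g\geq2$.
\end{theorem}

The curve is arbitrary in both statements. In genus two we do not settle the question for
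the remaining moduli spaces of type $\fg$.

As in \cite{Hw1,Hw2}, we work on Hecke curves. A quotient of $T_M$ of rank $q$ determines
a $q$-dimensional space of Higgs fields on a general bundle. Let $m$ be the dimension of
the space of their values at a general point of $\Sigma$. We bound the degree of the
quotient from below in terms of $m$, and we bound its rank from above by
\begin{equation}\label{intro}
q\leq(g-1)m .
\end{equation}
Both bounds are equalities for $T_M$ itself.

The bound \eqref{intro} has to be proved in every topological sector. For this we use the
idea by which Levin, Olshanetsky, Smirnov and Zotov constructed the
Knizhnik--Zamolodchikov--Bernard equations for non-trivial bundles on elliptic curves
\cite{LOSZ2,LOSZ1}; see also \cite{BFM,Sch}. A central element $\zeta$ defines a symmetry
of the extended Dynkin diagram, and hence a pair of transition operators with commutator
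$\zeta$. Their common eigenbasis in $\fg$ splits the adjoint bundle into line bundles. The
trivial summands correspond to a subalgebra $\tilde\fh_0$ of the Cartan subalgebra, which
carries the dynamical parameters of the $r$-matrix in \cite{LOSZ2}. We put this pair on
one handle of $\Sigma$. The non-trivial summands are then controlled by the classical
theta divisor, and the contribution of $\tilde\fh_0$ is removed by regluing the bundle at
one point.

The text is organized as follows. Section~\ref{s2} contains a computation with lattices in
the loop algebra. In Section~\ref{s3} it is applied to Hecke curves in the moduli spaces.
In Section~\ref{s4} we state the two main estimates (Propositions~\ref{p1} and~\ref{p2})
and deduce the Theorem. The transition operators, the facts about divisors on $\Sigma$
that we need, and the proofs of the two propositions are in the appendices.

\section{Loop algebras and the minimal orbit}\label{s2}

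\subsection{The grading defined by the highest root}

Fix Cartan and Borel subalgebras $\fh\subset\fb\subset\fg$. Let $\Pi$ be the set of simple
roots and $(\ ,\ )$ the Killing form. Let $(e,H,f)$ be the ${\rm sl}_2$-triple of the
highest root $\theta$, and let $\fc$ be its centralizer. The eigenspaces of $\ad H$, with
eigenvalues $-2,\dots,2$, give
\begin{equation}\label{grad}
\fg=\mC f\oplus\fg_{-1}\oplus(\mC H\oplus\fc)\oplus\fg_1\oplus\mC e .
\end{equation}
The adjoint orbit $\mO$ of $e$ is the minimal nilpotent orbit. It is invariant under
dilations, it spans $\fg$, and its closure is $\mO\cup\{0\}$. Its tangent space at $e$ is
\[
[\fg,e]=\mC H\oplus\fg_1\oplus\mC e .
\]
Put $d=\dim\mO$. Thus $d\geq2$ and $\dim\fg_{\pm1}=d-2$.

\subsection{A line in the affine flag variety}

Let $I\subset G^{\rm ad}(\mC[[t]])$ be the Iwahori subgroup defined by $\fb$. The elements
$et^{-1}$, $H$, $ft$ form the ${\rm sl}_2$-triple of the affine simple root. Let $S$ be
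the corresponding subgroup of the loop group, and $J=S\cdot I$ the corresponding minimal
parahoric subgroup. Then
\[
J/I=S/(S\cap I)\cong\mP^1 .
\]
A point $p\in J/I$ defines a lattice $L_p=\Ad_p\fg[[t]]$ in $\fg((t))$. Consider also the
lattice
\[
L^+=\fg[[t]]\oplus t^{-1}[\fg,e]\oplus\mC\,t^{-2}e .
\]

\begin{lemma}\label{l1}
All the $L_p$ are contained in $L^+$. The quotients $L^+/L_p$ form a vector bundle
\begin{equation}\label{N}
\cN\cong\cO(2)\oplus\cO(1)^{\oplus d}
\end{equation}
on $\mP^1$. The fiber of $\cO(2)$ at the point $p=1$ is spanned by $t^{-1}e$.
\end{lemma}

\begin{proof}
By \eqref{grad}, the loop algebra is the completed direct sum of the $S$-modules
\[
A_j=\langle et^{j-1},Ht^j,ft^{j+1}\rangle,\qquad
B_j=\fg_1t^{j-1}\oplus\fg_{-1}t^j,\qquad \fc\,t^j\qquad(j\in\mZ).
\]
Here $A_j$ is irreducible, $B_j$ is a sum of $d-2$ two-dimensional irreducible modules,
and $\fc\,t^j$ is trivial. The lattice $L^-=\fc[[t]]\oplus\prod_{j\geq1}(A_j\oplus B_j)$ is
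$S$-invariant, and
\[
L^+=L^-\oplus A_0\oplus A_{-1}\oplus B_0,\qquad
\fg[[t]]=L^-\oplus\langle H,ft\rangle\oplus\langle f\rangle\oplus\fg_{-1}.
\]
Hence $L^+$ is $S$-invariant, and $\cN$ is the sum of the homogeneous bundles with fibers
\[
A_0/\langle H,ft\rangle,\qquad A_{-1}/\langle f\rangle,\qquad B_0/\fg_{-1}.
\]
The first is $\cO(2)$. The second is dual to the kernel of the evaluation map
$H^0(\cO(2))\otimes\cO\to\cO(2)$, so it is $\cO(1)^{\oplus2}$. The third is
$\cO(1)^{\oplus(d-2)}$.
\end{proof}

\section{Moduli spaces and Hecke curves}\label{s3}

\subsection{The open part of the moduli space}\label{s31}

From now on $M$ is one of the spaces in the Theorem, and $\zeta$ is the characteristic
class of the induced $G^{\rm ad}$-bundles. The stack $\Bun^\zeta$ of $G^{\rm ad}$-bundles
of class $\zeta$ is smooth and irreducible of dimension $N$. Let
$\Bun^\circ\subset\Bun^\zeta$ be the open part formed by the stable bundles with no
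non-trivial automorphisms. It is a smooth variety. Let $M^\circ\subset M$ be its preimage.
We use the following standard facts.

\begin{enumerate}\itemsep=0pt
\item The complements of $\Bun^\circ$ in $\Bun^\zeta$ and of $M^\circ$ in $M$ have
codimension at least two. The map $M^\circ\to\Bun^\circ$ is finite and \'etale.
\item The divisor class group satisfies ${\rm Cl}(M)\otimes\mQ=\mQ\,\Theta$.
\end{enumerate}

We recall the reasons; see \cite{Fa} for the first fact. A bundle that is not stable has a
parabolic reduction with $\deg\fp\geq0$. Such bundles have codimension at least
$(g-1)\dim(\fg/\fp)+\deg\fp$ in the stack. This number is at least two, also for $g=r=2$,
where $\deg\fp$ is odd. A stable bundle with a non-trivial automorphism reduces to a proper
reductive subgroup of maximal rank, so these bundles have codimension at least $2(g-1)$.
Strictly semistable points occur in our cases only for $g\geq3$. They come from maximal
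Levi subgroups and have codimension at least $2(g-1)\dim(\fg/\fp)-1$ in $M$. Finally, $M$
is finite over the moduli space of $G^{\rm ad}$-bundles, and over $\Bun^\circ$ this map is
the quotient by a free action of a finite group of central twists.

In case (b) the moduli stack has Picard group $\mZ$ \cite{BLS,BH}. Together with the first
fact, this gives the second. A space from (a) is the image of a space from (b) under a
finite map, so the second fact holds for it too.

We denote a point of $M^\circ$ and its $G^{\rm ad}$-bundle by the same letter $P$. Let $K$
be the canonical bundle of $\Sigma$. Then
\[
T_PM=H^1(\Sigma,\ad P),\qquad T^*_PM=H^0(\Sigma,\ad P\otimes K).
\]
The elements of the second space are the \emph{Higgs fields}.

\subsection{Hecke curves}

Fix a point $x\in\Sigma$ with a local coordinate $t$. Let $\Bun_I$ be the stack of pairs
$(P,\fb_x)$, where $P\in\Bun^\zeta$ and $\fb_x$ is a Borel subalgebra of the fiber
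$\ad P_x$. Trivialize $P$ on the formal disk at $x$ so that $\fb_x=\fb$. Regluing $P$ by
$p\in J/I$ gives a bundle $P_p$. The sections of $\ad P_p$ on the disk form the lattice
$L_p$. The map
\[
\mP^1\to\Bun^\zeta,\qquad p\mapsto P_p,
\]
is the \emph{Hecke curve} of the pair $(P,\fb_x)$. These curves are the images of the
fibers of the $\mP^1$-bundle $\Bun_I\to\Bun_J$. Here $\Bun_J$ is the corresponding
component of the stack of bundles with a parahoric structure of type $J$ at $x$
\cite{He}.

\begin{lemma}\label{l2}
Let $M'\subset M^\circ$ be an open subset whose complement has codimension at least two.
For $(P,\fb_x)$ in a dense open subset of the flag bundle over $M'$, the Hecke curve lifts
to a map $\gamma\colon\mP^1\to M'$ with $\gamma(1)=P$.
\end{lemma}

\begin{proof}
Let $Z\subset\Bun^\zeta$ be the union of the complement of $\Bun^\circ$ and the image of
$M^\circ\setminus M'$. It is closed of codimension at least two. So is its preimage under
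the smooth map $\Bun_I\to\Bun^\zeta$. The image of this preimage in $\Bun_J$ is closed and
has positive codimension. Hence a general Hecke curve misses $Z$. Since $\mP^1$ is simply
connected, this curve lifts to the finite \'etale cover $M^\circ$ through any point over
$P$. The lift lies in $M'$.
\end{proof}

\subsection{Degrees on a Hecke curve}

Let $\gamma$ be as in Lemma~\ref{l2}, and let $\cE$ be a locally free quotient of the
tangent bundle of $M'$. Its dual fiber $U=\cE_P^*$ is a space of Higgs fields on $P$. In
the trivialization chosen above, write $\varphi=(\varphi_0+\varphi_1t+\cdots)\,dt$ and
define
\begin{equation}\label{jet}
\jmath\colon U\to[\fg,e]^*\oplus\mC,\qquad
\jmath(\varphi)=\bigl((\varphi_0,\,\cdot\,),\ (\varphi_1,e)\bigr).
\end{equation}

\begin{lemma}\label{l3}
We have $\deg\gamma^*T_M=d+2$. If $(\varphi_0,e)\neq0$ for some $\varphi\in U$, then
\[
\deg\gamma^*\cE\geq\rk\jmath+1 .
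\]
\end{lemma}

\begin{proof}
Let $\cA$ be the vector bundle on $\Sigma$ that equals $\ad P$ outside $x$ and has the
lattice $L^+$ at $x$. By Lemma~\ref{l1} it contains all the bundles $\ad P_p$, with
quotients $L^+/L_p$. Since $H^0(\ad P_p)=0$, taking direct images on $\mP^1$ gives an exact
sequence
\begin{equation}\label{seq}
0\to H^0(\cA)\otimes\cO\to\cN\to\gamma^*T_M\to H^1(\cA)\otimes\cO\to0 .
\end{equation}
Therefore $\deg\gamma^*T_M=\deg\cN=d+2$.

At $p=1$ the middle arrow sends a principal part to its class in $H^1(\ad P)$. The Serre
pairing of this class with a Higgs field is
\[
\Res_x\bigl(\varphi,\ t^{-1}X+c\,t^{-2}e\bigr)=(\varphi_0,X)+c\,(\varphi_1,e),
\qquad X\in[\fg,e],\quad c\in\mC .
\]
Thus the map $\cN\to\gamma^*\cE$ at $p=1$ is the transpose of $\jmath$. Its image sheaf
$\cI$ is a vector bundle of rank at least $\rk\jmath$.

By \eqref{N}, every summand of $\cI$ has degree at least one. By the assumption and
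Lemma~\ref{l1}, the map $\cO(2)\to\cI$ is non-zero, so some summand has degree at least
two. Hence $\deg\cI\geq\rk\jmath+1$. By \eqref{seq} the sheaf $\gamma^*\cE/\cI$ is a
quotient of a trivial bundle, so its degree is non-negative.
\end{proof}

\section{Non-trivial bundles and stability}\label{s4}

\subsection{A split bundle in each topological sector}\label{s41}

For every $\zeta\in\cZ$ there are elements $\cQ,\Lambda\in\bar G$ of finite order such that
\begin{equation}\label{QL}
\cQ\Lambda\cQ^{-1}\Lambda^{-1}=\zeta .
\end{equation}
The element $\cQ$ is a regular element of the Cartan subgroup, and $\Lambda$ represents an
element $w$ of the Weyl group (see Appendix~\ref{aA}). Take the standard generators
$a_i,b_i$ of $\pi_1(\Sigma)$. Send $a_1$ to $\cQ$, $b_1$ to $\Lambda$, and the other
generators to $1$. By \eqref{QL} this defines a flat $G^{\rm ad}$-bundle $P_0$ of
characteristic class $\zeta$.

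The operators $\Ad_\cQ$ and $\Ad_\Lambda$ commute and have finite order, so they have a
common eigenbasis. An explicit one is the generalized sine basis of \cite{LOSZ1,LOSZ2}.
Since $\cQ$ is regular, their common fixed space is $\tilde\fh_0=\fh^w$. Consequently
\begin{equation}\label{split}
\ad P_0=\bigl(\tilde\fh_0\otimes\cO_\Sigma\bigr)\oplus\bigoplus_j\cL_j .
\end{equation}
The line bundles $\cL_j$ come from non-trivial unitary characters of $\pi_1(\Sigma)$.
Therefore they have degree zero and are holomorphically non-trivial.

\subsection{Two estimates}

The splitting \eqref{split} leads to the following statement.

\begin{proposition}\label{p1}
For every $\zeta\in\cZ$ there are distinct points $x_1,\dots,x_{g-1}\in\Sigma$ such that
the evaluation map
\[
H^0(\Sigma,\ad P\otimes K)\to\bigoplus_{i=1}^{g-1}(\ad P\otimes K)_{x_i}
\]
is injective for all $P$ in a dense open substack of $\Bun^\zeta$.
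\end{proposition}

The second estimate concerns the first component of the map \eqref{jet}.

\begin{proposition}\label{p2}
Let $V\subset\fg$ be a subspace of dimension $m$. For $y$ in a dense open subset of $\mO$,
the map $V\to[\fg,y]^*$ given by the Killing form has rank at least $dm/n$. The inequality
is strict if $0<m<n$.
\end{proposition}

Both propositions are proved in Appendix~\ref{aC}.

\subsection{Proof of the Theorem}

It is enough to consider saturated subsheaves $\cF\subset T_M$. Then $\cE=T_M/\cF$ is
torsion free of some rank $q$, with $0<q<N$. It is locally free on an open subset
$M'\subset M^\circ$ whose complement has codimension at least two.

By Section~\ref{s31} and Lemma~\ref{l3}, the class $c_1(T_M)$ is a positive multiple of
$\Theta$, and
\[
c_1(\cE)=\lambda\,c_1(T_M),\qquad\lambda=\frac{\deg\gamma^*\cE}{d+2},
\]
for any lifted Hecke curve $\gamma$ in $M'$. So we have to prove that $\lambda>q/N$, that
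is,
\begin{equation}\label{goal}
\deg\gamma^*\cE>(d+2)\,\frac qN .
\end{equation}

\emph{1. The rank.} For $P\in M'$ put $U_P=\cE_P^*$. Let $m\geq1$ be the maximal rank of
the evaluation map $U_P\to(\ad P\otimes K)_x$ over all $(P,x)\in M'\times\Sigma$. Put
$\nu=m/n$, so that $0<\nu\leq1$. Proposition~\ref{p1}, applied to a general $P\in M'$,
gives
\begin{equation}\label{rank}
q\leq(g-1)m,\qquad\text{that is,}\qquad \frac qN\leq\nu .
\end{equation}

\emph{2. The first derivatives.} Suppose that $q>m$. We claim that there is a pair $(P,x)$
at which the evaluation has rank $m$ and some $\varphi\in U_P$ has a simple zero.

Choose $P$ and a small disk in $\Sigma$ on which the rank is $m$. Let
$\psi_1,\dots,\psi_q$ be a basis of $U_P$. The kernels of the evaluation maps form a
subbundle of rank $q-m$ in the trivial bundle with fiber $U_P$. A section
$\sum c_i(t)\psi_i$ of this subbundle satisfies $\sum c_i(t)\psi_i(t)=0$, and hence
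\[
\sum c_i'(t)\psi_i(t)=-\sum c_i(t)\psi_i'(t).
\]
If the claim is false, the right-hand side vanishes. The subbundle is then preserved by
differentiation, so it is spanned by constant vectors. These are non-zero Higgs fields
that vanish on the whole disk, which is impossible.

The claim says that the evaluation has rank $m$ and the evaluation of first jets has rank
greater than $m$. This is an open condition on $(P,x)$.

\emph{3. The degree.} Put $\epsilon=1$ if $q>m$, and $\epsilon=0$ if $q=m$. By Step~2 we
can fix $x$ so that the following holds for general $P$. The values of $U_P$ at $x$ form
an $m$-dimensional space $V$, and, if $\epsilon=1$, some $\psi\in U_P$ has a simple zero
at $x$.

Choose a general $P$ and then a general Borel subalgebra $\fb_x$. By Lemma~\ref{l2} we
obtain a Hecke curve $\gamma$ in $M'$. The highest root vector $e$ of $\fb_x$ is a general
point of the minimal orbit in $\ad P_x$. This orbit spans the fiber. Hence $e$ is not
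orthogonal to $V$, and, if $\epsilon=1$, it is not orthogonal to the derivative of $\psi$
at $x$. In that case $\jmath(\psi)=(0,c)$ with $c\neq0$.

Proposition~\ref{p2} now gives $\rk\jmath\geq d\nu+\epsilon$. By Lemma~\ref{l3},
\begin{equation}\label{degree}
\deg\gamma^*\cE\geq d\nu+1+\epsilon,
\end{equation}
and the inequality is strict if $\nu<1$.

\emph{4. Genus at least three.} If $q>m$, then \eqref{degree} and \eqref{rank} give
\[
\deg\gamma^*\cE\geq d\nu+2\geq d\,\frac qN+2>(d+2)\,\frac qN ,
\]
because $q<N$. If $q=m$, then $q/N=\nu/(g-1)\leq\nu/2$. Since $d\geq2$,
\[
\deg\gamma^*\cE\geq d\nu+1>(d+2)\,\frac\nu2\geq(d+2)\,\frac qN .
\]
This proves \eqref{goal} for $g\geq3$.

\emph{5. Genus two.} Here $M={\rm SU}_\Sigma(r,\xi)$ with $\deg\xi$ prime to $r$. By
\eqref{rank} we have $q=m$, so $\nu=q/N<1$. Thus \eqref{degree} becomes
\[
\deg\gamma^*\cE>d\nu+1 .
\]
If $\nu\leq1/2$, the right-hand side is at least $(d+2)\nu$, and \eqref{goal} follows.

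If $\nu>1/2$, the right-hand side exceeds $(d+2)/2$, so $\lambda>1/2$. By Ramanan's
theorem \cite{Ra}, ${\rm Pic}(M)\cong\mZ$ and $c_1(T_M)$ is twice the ample generator.
Hence $2\lambda$ is an integer, and $\lambda\geq1>q/N$. \qed

\subsection{Tensor bundles}

In the smooth case the Theorem can be combined with the following result of Hwang and Mok
\cite{HM}. Suppose that the structure group of the tangent bundle of a uniruled projective
manifold of dimension $N$ reduces holomorphically to a proper connected reductive subgroup
of ${\rm GL}_N$ that acts irreducibly. Then the manifold is a Hermitian symmetric space.

\begin{corollary}
Let $M={\rm SU}_\Sigma(r,\xi)$, where $g\geq2$ and $\deg\xi$ is prime to $r$. The bundle
associated with $T_M$ by any irreducible rational representation of ${\rm GL}_N$ is
stable. In particular, all the bundles $\Omega^k_M$, $1\leq k\leq N$, and all symmetric
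powers of $T_M$ are stable.
\end{corollary}

\begin{proof}
By the Theorem and \cite{UY}, the bundle $T_M$ has a Hermite--Einstein connection with
irreducible holonomy. A Fano manifold is simply connected, so the holonomy group is
connected. A connected irreducible Lie subgroup of ${\rm U}(N)$ is closed. Its
complexification is therefore reductive, and it gives a holomorphic reduction of the
structure group of $T_M$.

Since $H^0(M,T_M)=0$ \cite{NR1}, the manifold $M$ is not homogeneous. By the result of
Hwang and Mok, the holonomy group is ${\rm U}(N)$. The associated bundles then carry
Hermite--Einstein connections with irreducible holonomy, and so they are stable.
\end{proof}

\appendix

\section{The transition operators}\label{aA}

We recall the solution of \eqref{QL} used in \cite{LOSZ1,LOSZ2}. Let $h$ be the Coxeter
number and $\rho^\vee$ the half-sum of the positive coroots. Put
\[
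\kappa=\rho^\vee/h,\qquad\cQ=\exp(2\pi i\kappa).
\]
We have $0<\alpha(\kappa)<1$ for every positive root $\alpha$, so $\cQ$ is regular. The
affine simple roots are the functions $\alpha\in\Pi$ and $1-\theta$ on $\fh$. They all take
the value $1/h$ at $\kappa$, and this property determines $\kappa$.

The stabilizer of the fundamental alcove in the extended affine Weyl group is isomorphic
to $\cZ$ \cite[Chapter~VI, \S2]{Bou}. The element corresponding to $\zeta$ has the form
$u\mapsto w(u)+\varpi^\vee$, where $w$ is in the Weyl group and
$\exp(2\pi i\varpi^\vee)=\zeta$. It permutes the affine simple roots and therefore fixes
$\kappa$. Thus $\kappa-w(\kappa)=\varpi^\vee$.

Let $\Lambda\in\bar G$ be a representative of $w$ in the finite group generated by the
standard lifts of the simple reflections. Then
\[
\cQ\Lambda\cQ^{-1}\Lambda^{-1}=\exp2\pi i\bigl(\kappa-w(\kappa)\bigr)=\zeta .
\]

\section{Divisors of degree $g-1$}\label{aB}

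\begin{lemma}\label{l4}
Let $\cL_j$ be finitely many non-trivial line bundles of degree zero on $\Sigma$. A general
effective divisor $D$ of degree $g-1$ has the following properties:
\begin{enumerate}\itemsep=0pt
\item $H^0(\cO(D))=\mC$, and $H^0(\cL_j(D))=0$ for all $j$;
\item there is a holomorphic differential $\omega$ with only simple zeros whose divisor is
$D+D'$, where $D'$ is effective.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes of effective divisors of degree $g-1$ form the theta divisor $W_{g-1}$. It is
irreducible, and $h^0=1$ at its general point. It defines a principal polarization, so no
non-zero translation preserves it. Hence $\cL_j(D)\notin W_{g-1}$ for general $D$. This
proves the first property.

If $h^0(\cO(D))=1$, then by the Riemann--Roch theorem $D$ is contained in a unique
canonical divisor. The resulting map from an open subset of ${\rm Sym}^{g-1}\Sigma$ to
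$|K|=\mP^{g-1}$ has finite fibers, so it is dominant. The system $|K|$ has no base points,
so its general member is reduced.
\end{proof}

\section{Proofs of Propositions \ref{p1} and \ref{p2}}\label{aC}

\begin{proof}[Proof of Proposition \ref{p1}]
Apply Lemma~\ref{l4} to the line bundles in \eqref{split}, and write
$D'=x_1+\dots+x_{g-1}$. The kernel of the evaluation map is
\[
H^0\bigl(\ad P\otimes K(-D')\bigr)\cong H^0\bigl(\ad P(D)\bigr).
\]
By semicontinuity and the irreducibility of $\Bun^\zeta$, it is enough to find one bundle
of class $\zeta$ for which this space is zero. By \eqref{split} and Lemma~\ref{l4},
\begin{equation}\label{h0}
H^0\bigl(\ad P_0(D)\bigr)=\tilde\fh_0 .
\end{equation}
We deform $P_0$ so that these sections disappear.

1. Take a point $z\in D$ with a local coordinate $t$. Near $z$ use a flat trivialization
of $P_0$ in which the sections \eqref{h0} are the constants $u\in\tilde\fh_0\subset\fg$.
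Choose root vectors with $(E_\alpha,E_{-\alpha})=1$ and put
\[
Y=\sum_{\alpha\in\Pi}(E_\alpha+E_{-\alpha}).
\]
For $u,v\in\fh$ we have $[Y,u]=\sum_{\alpha\in\Pi}\alpha(u)(E_{-\alpha}-E_\alpha)$, and
therefore
\begin{equation}\label{form}
\bigl([Y,[Y,u]],v\bigr)=-\bigl([Y,u],[Y,v]\bigr)=2\sum_{\alpha\in\Pi}\alpha(u)\alpha(v).
\end{equation}

Reglue $P_0$ on a punctured disk around $z$ by the holomorphic transition function
$\exp(\varepsilon Y/t)$. This gives a holomorphic family of bundles $P_\varepsilon$,
$\varepsilon\in\mC$, all of class $\zeta$. A section of $\ad P_\varepsilon(D)$ is a
holomorphic section $s$ of $\ad P_0(D)$ over $\Sigma\setminus z$ such that
\begin{equation}\label{cond}
\exp(\varepsilon\,t^{-1}\ad Y)\,s\quad\text{has at most a simple pole at }z .
\end{equation}

2. Suppose that $H^0(\ad P_\varepsilon(D))\neq0$ for all small $\varepsilon$. Near
$\varepsilon=0$ these spaces are the kernels of a matrix that depends holomorphically on
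$\varepsilon$. Hence there is a non-zero holomorphic family of sections. After dividing by
a power of $\varepsilon$, it has the form
\[
s=s_0+\varepsilon s_1+\varepsilon^2s_2+\cdots,\qquad s_0\neq0 .
\]
By \eqref{cond}, each of the expressions
\[
s_0,\qquad s_1+\frac{[Y,s_0]}t,\qquad
s_2+\frac{[Y,s_1]}t+\frac{[Y,[Y,s_0]]}{2t^2}
\]
has at most a simple pole at $z$. By \eqref{h0}, the first condition gives
$s_0=u\in\tilde\fh_0$. The second then shows that $s_1$ has at most a simple pole, so
$s_1\in\tilde\fh_0$ as well. The third gives
\begin{equation}\label{s2pole}
s_2=-\frac{[Y,[Y,u]]}{2t^2}+O(t^{-1}).
\end{equation}

3. Any $v\in\tilde\fh_0$ is a global section of $\ad P_0$, so $(s_2,v)\,\omega$ is a
meromorphic differential on $\Sigma$. It is regular outside $z$, because $\omega$ vanishes
on $D$. Its residue at $z$ is therefore zero. Since $\omega$ has a simple zero at $z$,
formulas \eqref{s2pole} and \eqref{form} give
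\[
\sum_{\alpha\in\Pi}\alpha(u)\alpha(v)=0\qquad\text{for all }v\in\tilde\fh_0 .
\]
The space $\tilde\fh_0=\fh^w$ is invariant under complex conjugation with respect to the
real span of the coroots. Taking $v=\bar u$, we get $u=0$. This contradicts $s_0\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
For a subspace $W\subset\fg$ put
\[
a(W)=\min_{y\in\mO}\dim\bigl(W\cap[\fg,y]\bigr).
\]
The minimum is attained on a dense open subset of $\mO$. For general $y$ the map
$V\to[\fg,y]^*$ has rank $d-a(V^\perp)$. So we have to show that
\begin{equation}\label{aW}
a(W)\leq\frac dn\,\dim W,
\end{equation}
with strict inequality if $0\neq W\neq\fg$.

1. For \eqref{aW} we use the familiar argument that a maximal destabilizing subobject is
invariant. The function $a$ is $G^{\rm ad}$-invariant. Choosing $y$ general for four
subspaces at once, we see that
\begin{equation}\label{super}
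a(W+W')+a(W\cap W')\geq a(W)+a(W').
\end{equation}
Let $c$ be the maximum of $a(W)/\dim W$ over all $W\neq0$. Call $W$ \emph{extremal} if
$a(W)=c\dim W$. By \eqref{super}, sums and intersections of extremal subspaces are
extremal. The sum of all extremal subspaces is non-zero, extremal and invariant. Since
$\fg$ is simple, this sum is $\fg$. Hence $c=a(\fg)/n=d/n$.

2. Suppose that some extremal subspace differs from $0$ and $\fg$. Choose a minimal such
subspace $W_1$. Its translates span $\fg$. By minimality, each translate either lies in a
given sum of translates or meets that sum in zero. Thus
\[
\fg=W_1\oplus\dots\oplus W_k,\qquad k\geq2,
\]
where all the $W_i$ are extremal. Since $\sum a(W_i)=d$, for general $y\in\mO$ we have
\begin{equation}\label{dec}
[\fg,y]=\bigoplus_{i=1}^k\bigl([\fg,y]\cap W_i\bigr).
\end{equation}

Let $X_i$ be the closure of the projection of $\mO$ to $W_i$. It is an irreducible cone
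that spans $W_i$. As $[\fg,y]$ is the tangent space of $\mO$ at $y$, formula \eqref{dec}
shows that $\dim X_i=a(W_i)$. The inclusion
\[
\mO\cup\{0\}\subset X_1\times\dots\times X_k
\]
is then an inclusion of closed irreducible varieties of the same dimension $d$. So it is
an equality.

The left-hand side is smooth away from the origin. Because $k\geq2$, for each $i$ it
contains a non-zero point whose $i$-th component is zero. Hence each $X_i$ is smooth at
zero. A cone that is smooth at its vertex is a linear space, so $X_i=W_i$. It follows that
every element of $\fg$ is nilpotent, which is absurd.
\end{proof}

\end{document}
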